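\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}{\noindent{\bf Proof }\ }
\newcommand{\qed}{\hfill$\square$\medskip}

\newtheorem{defi}{Definition}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{rem}[defi]{Remark}
\newtheorem{lemma}[defi]{Lemma}

\begin{document}

\title{Entire Curves of Finite Order on Algebraic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and results}

Let us fix the notation (more details are in section 2). Let $X$ be a complex projective manifold with K\"ahler form $\omega$, Kodaira dimension $\kappa_X$ and irregularity $q_X$. An entire curve is a nonconstant holomorphic map $f:\C\to X$. It is algebraically degenerate if its image is not Zariski dense. Its order is
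$$\rho_f=\limsup_{r\to\infty}\frac{\log T_f(r)}{\log r},\qquad T_f(r)=\int_1^r\frac{dt}{t}\int_{|z|<t}f^*\omega .$$
Brody curves, that is, entire curves with bounded derivative, have order at most 2. If $X$ is a surface with $\kappa_X=1$, let $B$ be the base of the elliptic fibration of its minimal model and $m_1,\dots,m_k$ the multiplicities of the multiple fibers. We put
$$d_X=2g(B)-2+\sum_i\Big(1-\frac1{m_i}\Big).$$

Dethloff--Lu '07 \cite{DL} used the bound on the order to show that Brody curves degenerate on log surfaces of log irregularity 2 and log Kodaira dimension 2. In log Kodaira dimension 1 they needed an extra hypothesis, and they gave an example where degeneracy fails without it. For surfaces of general type, assumptions on the growth have since become unnecessary. After the work of Noguchi--Winkelmann--Yamanoi '07 \cite{NWY} and Lu--Winkelmann '12 \cite{LW} in maximal Albanese dimension, Guo--Hou--Xie '26 \cite[Theorem 1.1]{GHX1} obtained the following, together with its logarithmic version.

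\begin{theo}[Guo--Hou--Xie]\label{ghx}
Every entire curve on a smooth projective surface of general type is algebraically degenerate.
\end{theo}

This paper is about the other surfaces, where growth does matter. Ruled surfaces with $q_X\ge2$ and elliptic surfaces with $d_X>0$ obviously carry no Zariski dense entire curve. Those which remain are the special surfaces of Campana '04 \cite{Ca}. On the elliptic ones, Buzzard--Lu '00 \cite{BL} produced Zariski dense entire curves, with no control of their growth. We determine when such a curve can have finite order.

The answer involves one more notion. Let $E=\C/\Lambda$ be an elliptic curve and $\pi:X\to E$ a morphism whose generic fiber is a torsor under an abelian variety $A$ over $\C(E)$. A {\it section} over an open set $U\subset\C$ is a holomorphic map $s:U\to X$ with $\pi(s(z))=z \bmod\Lambda$. For $\lambda\in\Lambda$ put $\tau_\lambda s(z)=s(z+\lambda)$. The fiberwise difference $\tau_\lambda s-s$ is a section of the family of abelian varieties defined by $A$. We call a section $s$ over $\C$ {\it quasi-polynomial} if there are a subgroup $\Lambda'\subset\Lambda$ of finite index and an integer $k\geq0$ such that
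$$(\tau_{\lambda_0}-1)\cdots(\tau_{\lambda_k}-1)s=0\qquad\text{for all }\lambda_0,\dots,\lambda_k\in\Lambda'.$$
We call it {\it periodic} if one can take $k=0$. A section over $\C$ is periodic if and only if it has finitely many translates, that is, if and only if its image is an algebraic curve.

If $\kappa_X=1$ and $d_X=0$, the minimal model of $X$ has a finite \'etale cover $X'$ which is an elliptic fibration without multiple fibers over an elliptic curve $E$. Our main result is the following classification.

\begin{theo}\label{main}
A smooth projective surface $X$ carries a Zariski dense entire curve of finite order if and only if one of the following holds:
\begin{itemize}
\item[\rm(a)] $\kappa_X=-\infty$ and $q_X\le1$;
\item[\rm(b)] $\kappa_X=0$;
\item[\rm(c)] $\kappa_X=1$ and $d_X<0$;
\item[\rm(d)] $\kappa_X=1$, $d_X=0$, and $X'\to E$ has a quasi-polynomial section which is not periodic.
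\end{itemize}
In case {\rm(d)} the Jacobian of $X'\to E$ has positive Mordell--Weil rank over some finite \'etale cover of $E$, and all Zariski dense entire curves have order at least $4$.
\end{theo}

Thus every projective K3 surface carries a Zariski dense entire curve of finite order. On the other hand, there are special surfaces whose Zariski dense entire curves all have infinite order. The universal elliptic curve over $X_1(11)$ is one (Corollary~\ref{mod}). Case (d) does occur, and the existence of a Zariski dense curve of finite order is not invariant under deformation (Proposition~\ref{ex}). The proofs are in section 4.

The degeneracy statement behind Theorem~\ref{main} holds in every dimension.

\begin{theo}\label{polya}
Let $X$ be a projective manifold and $\pi:X\to E$ a morphism whose generic fiber is a torsor under $A$. Assume that $A$ has no nonzero constant isogeny factor over any finite \'etale cover of $E$. Then every entire curve $f:\C\to X$ of finite order which is not contained in a fiber has the form
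$$f=s\circ P,$$
where $P$ is a polynomial and $s$ is a quasi-polynomial section. If $\rho_f<4$, then $s$ is periodic.
\end{theo}

\begin{cor}\label{brody}
Let $X$ be a projective manifold of any dimension with a surjective morphism onto an elliptic curve, with connected fibers. Assume that the Albanese varieties of the smooth fibers are not all isomorphic. Then every entire curve of order less than $4$ in $X$, in particular every Brody curve, is algebraically degenerate.
\end{cor}

\noindent Note that $X$ need not be of general type. These two results are proved in section 3.

\begin{rem}\rm
We do not settle the Green--Griffiths conjecture in higher dimension, even for Brody curves. We also do not decide when the curves in cases (b) and (c) can be taken to be Brody curves.
\end{rem}

Some related work should be mentioned. The sharp second main theorem of Guo--Hou--Xie '26 \cite{GHX2} gives $T_{\pi\circ f}=o(T_f)$, outside a small set of radii, for a Zariski dense curve in $X'$. This excludes Brody curves on these surfaces, but it does not exclude curves of larger finite order. Campana--Winkelmann '23 \cite{CW} constructed dense entire curves of order zero on rationally connected manifolds. Winkelmann '05 \cite{Wi} found a blow-up of an abelian threefold with dense entire curves but no Zariski dense Brody curve; there the dense curves can still be taken of order 2. Mordell--Weil groups in unramified abelian towers, which consist of our periodic sections, are studied in \cite{MW}.

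Here is an outline of the proofs. Theorem~\ref{polya} is an analogue for abelian fibrations of the theorems on integer valued entire functions which began with P\'olya '15 \cite{Po} (for lattices see Gramain '81 \cite{Gr}). As is usual in that subject, we use the pigeonhole principle to obtain a linear recurrence. The new point is Lemma~\ref{spread}. The Lie algebra of the N\'eron model is a negative vector bundle, so a section which is close to zero on a large disc is exponentially close to zero just inside its boundary. This is a local form of the repulsion between sections found by Mumford '65 \cite{Mu}. It forces the section to be close to zero on a larger disc, and the process does not stop. We measure sections by the Betti form, as in the partial heights of Xie--Yuan '23 \cite{XY}.

For the existence statements we construct entire curves which wind with polynomial speed around a smooth elliptic curve as $z\to\infty$. On a K3 surface we deform a rational curve, allowing a pole at one point in the direction of a moving elliptic curve. This removes the obstruction, much as attaching curves does in Graber--Harris--Starr '03 \cite{GHS}.

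\section{Some Preliminaries}

We write $D(z,r)$ for the open disc in $\C$ with center $z$ and radius $r$, and $\bar D(z,r)$ for its closure. The letter $C$ denotes positive constants which may change from line to line.

\subsection{Curves of finite order}

An entire curve has finite order if and only if the area $\int_{|z|<r}f^*\omega$ is bounded by a power of $r$ for large $r$. Let $f$ be Zariski dense in $X$ and let $\phi:X\dashrightarrow Y$ be a rational map to a projective variety. By the first main theorem $T_{\phi\circ f}=O(T_f)$. If $\phi$ is generically finite, the pull-back of an ample divisor is big, and then also $T_f=O(T_{\phi\circ f})$ (see \cite[Chapter 2]{NW}). Since entire curves lift to \'etale covers, the set of orders of Zariski dense entire curves is unchanged by birational maps and by finite \'etale covers.

\subsection{N\'eron models and logarithms}

Let $B$ be a smooth projective curve and $A$ an abelian variety over $\C(B)$. We denote by $\cA$ both the N\'eron model of $A$ and its sheaf of holomorphic sections, and by $\cL$ its Lie algebra, a vector bundle on $B$. Let $S\subset B$ be a finite set outside of which $\cA$ is an abelian scheme. Let $j:B\setminus S\to B$ be the inclusion and $\V$ the local system of periods on $B\setminus S$.

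N\'eron models commute with \'etale base change and with the extensions $\cO_{B,b}\subset\C\{t\}$ \cite[7.2]{BLR}. So a section over a punctured disc which extends holomorphically to a projective model of $A$ also extends to $\cA$, and conversely. There is an exact sequence
\begin{equation}\label{exp}
0\to j_*\V\to\cL\stackrel{\exp}{\longrightarrow}\cA\to\mathcal F\to0,
\end{equation}
where $\mathcal F$ is supported on $S$ and its stalks are the finite groups of components.

For elliptic surfaces (\ref{exp}) is due to Kodaira '63 \cite{Ko2}. In general, the only point to check is that an invariant period extends as a section of $\cL$. Now $A$ is an isogeny factor of the Jacobian of a fibered surface $\phi:Y\to B$ with a section, and isogenies induce isomorphisms of Lie algebras. Hence $\cL$ is a direct summand of $R^1\phi_*\cO_Y$ \cite[8.4, 9.5]{BLR}. By the local invariant cycle theorem, a multiple of an invariant period comes from $R^1\phi_*\Z$, so it extends.

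A {\it logarithm} of a section $s$ of $\cA$ is a holomorphic section $v$ of $\cL$ with $\exp v=s$.

\begin{lemma}\label{fill}
Let $s$ be a section of $\cA$ near a closed disc whose center $a$ is its only point in $S$. Then any logarithm $v$ of $s$ defined near the boundary circle extends to the disc.
\end{lemma}

\pf Over $B\setminus S$ the exponential map is a covering, so $v$ extends to the punctured disc. Near $a$ we have $ns=\exp v_0$ for some $n\geq1$. Then $nv-v_0$ is a section of $j_*\V$, so it is holomorphic at $a$. \qed

\begin{lemma}\label{ample}
Let $B=E$ be an elliptic curve and let $A$ be as in Theorem~\ref{polya}. Then the dual bundle $\cL^*$ is ample.
\end{lemma}

\pf As above, $\cL^*$ is a direct summand of $\phi_*\omega_{Y/E}$. By theorems of Fujita and Deligne, over an elliptic curve this bundle is the direct sum of an ample bundle and of torsion line bundles (see Catanese--Dettweiler '17 \cite{CD}). By the Krull--Schmidt theorem the same holds for $\cL^*$. If a torsion summand occurred, $\cL$ would have a nonzero global section $v$ over some \'etale cover. The sections $\exp(tv)$, $t\in\C$, would then form an uncountable subgroup of the Mordell--Weil group. This contradicts the Lang--N\'eron theorem. \qed

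\subsection{The size of a section}

Until the end of subsection 3.3 we are in the situation of Theorem~\ref{polya}. We choose $S$ so that $X$ is a torsor under $\cA$ over $E\setminus S$. We pull back $\cA$, $\cL$, $\V$ and $S$ to $\C$ and keep their names.

An ample bundle on a curve has a Griffiths positive metric (Umemura '73 \cite{Um}). So by Lemma~\ref{ample} there are a $\Lambda$-invariant hermitian metric on $\cL$ and a constant $c>0$ such that $\log|v|-c|z-z_0|^2$ is subharmonic for every local holomorphic section $v\not\equiv0$ and every $z_0$. By the maximum principle,
\begin{equation}\label{decay}
|v(z)|\le e^{-c(\rho^2-|z-z_0|^2)}\max_{\bar D(z_0,\rho)}|v|\qquad\text{for }z\in\bar D(z_0,\rho).
\end{equation}

\begin{lemma}\label{nofd}
A finite dimensional $\Lambda$-stable subspace of $H^0(\C,\cL)$ is zero.
\end{lemma}

\pf On such a space $\tau_\lambda$ has norm at most $e^{C(1+|\lambda|)}$. So its elements satisfy $|v(z)|=O(e^{C|z|})$. Let $\rho\to\infty$ in (\ref{decay}). \qed

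Fix $0<\delta<1/100$ such that the discs $D(a,10\delta)$, $a\in S$, are disjoint, and put
$$G=\C\setminus\bigcup_{a\in S}D(a,3\delta).$$
For $z\in G$ and a section $s$ of $\cA$ over $D(z,2\delta)$, define the {\it size}
$$\|s\|_z=\min\Big\{\sup_{D(z,\delta)}|v|\ :\ v\text{ is a logarithm of }s\text{ on }D(z,\delta)\Big\}.$$
We have $\|s\pm s'\|_z\le\|s\|_z+\|s'\|_z$ and $\|\tau_\lambda s\|_z=\|s\|_{z+\lambda}$. The set of points at distance at least $\delta$ from $S$ is compact modulo $\Lambda$. This makes all constants below independent of $z$.

\begin{lemma}\label{size}
If $z\in G$ and $s_1,s_2$ are sections of $X$ over $D(z,2\delta)$, then
$$\|s_1-s_2\|_z^2\le C\Big(1+\int_{D(z,2\delta)}(s_1^*\omega+s_2^*\omega)\Big).$$
\end{lemma}

\pf Let $v$ be a logarithm of $s=s_1-s_2$ on $D=D(z,2\delta)$. In suitable frames the periods are $\Delta\Z^g+\Pi\Z^g$, where $\Delta$ is a constant diagonal matrix and $\Pi$ is holomorphic and symmetric with positive imaginary part. Write $v=x+\Pi y$ with real vectors $x,y$. The form
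$$\theta=dx+\Pi\,dy=dv-(d\Pi)y$$
has type $(1,0)$. The Betti form $\beta=\sum dx_i\wedge dy_i$ is a smooth form on the abelian scheme, and
$$s^*\beta=\tfrac i2\,{}^t\theta\wedge(\operatorname{Im}\Pi)^{-1}\bar\theta .$$
Hence the Dirichlet integral of $(x,y)$ over $D$ is at most $C\int_Ds^*\beta$. The difference map is holomorphic over $E\setminus S$, so this is at most $C\int_D(s_1^*\omega+s_2^*\omega)$.

Subtracting a period from $v$, we may assume that the mean of $(x,y)$ is bounded. Poincar\'e's inequality then bounds $\int_D|v|^2$ by the right hand side in the lemma. Since $|v|^2$ is subharmonic, the lemma follows. \qed

\section{Proof of Theorem~\ref{polya} and some applications}

\subsection{Spreading of logarithms}

Fix $0<\eta\le1$ such that every nonzero period has norm greater than $2\eta$ at every point at distance at least $\delta$ from $S$. At such a point a section has at most one logarithm of norm at most $\eta$. We say that a section of $\cA$ is {\it small} on a closed disc if it has a logarithm $v$ near that disc with $|v|\le\eta$ on the disc.

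\begin{lemma}\label{spread}
There is a constant $C_0$ with the following property. Let $M\ge2$ and $\rho\ge C_0\log M$. Let $s$ be a section of $\cA$ over $D(z_0,\rho+5)$ such that $\|s\|_z\le M$ for all $z\in G\cap D(z_0,\rho+4)$. If $s$ is small on $\bar D(z_0,\rho)$, then it is small on $\bar D(z_0,\rho+2)$.
\end{lemma}

\pf We take $C_0\geq10$. Let $v$ be the small logarithm. By (\ref{decay}), $|v|\le e^{-c\rho}$ on $\bar D(z_0,\rho-1)$.

Let $z\in G\cap D(z_0,\rho+3)$. Following the radius through $z$ and going around the discs $D(a,3\delta)$, we find points $z_1,\dots,z_m=z$ of $G\cap D(z_0,\rho+4)$ such that
$$|z_1-z_0|<\rho-2,\qquad |z_{i+1}-z_i|\le\delta/4,\qquad m\le m_0,$$
where $m_0$ depends only on $\delta$. Continue $v$ along this chain to logarithms $v_i$ on $D(z_i,\delta)$.

Each $v_{i+1}$ is the sum of a logarithm bounded by $M$ and of a period. The norm of this period at $z_{i+1}$ is at most $M+|v_i(z_{i+1})|$, and it varies by a bounded factor over $D(z_{i+1},\delta)$. By induction, $|v_i|\le CM$ on $D(z_i,\delta)$ for all $i$.

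Let $e_i$ be the supremum of $|v_i|$ on $D(z_i,\delta/4)$. Since $D(z_{i+1},\delta/4)\subset D(z_i,\delta/2)$, the three circles theorem for $\log|v_i|$ gives $e_{i+1}\le(CMe_i)^{1/2}$. Therefore
$$e_m\le CM\exp(-2^{-m_0}c\rho),$$
which is at most $\eta$ if $C_0$ is large enough.

So $s$ has a logarithm of norm at most $\eta$ near every point of $G\cap D(z_0,\rho+3)$. By uniqueness these logarithms glue. By Lemma~\ref{fill} the result extends to each disc $D(a,3\delta)$ which meets $\bar D(z_0,\rho+2)$. It is bounded by $\eta$ there by the maximum principle. \qed

\subsection{A linear recurrence}

Let $H=\{\re z>R\}$ be a half plane. We call a section $s$ of $\cA$ over $H$ {\it tempered} if there is $N$ such that $\|s\|_z\le(2+|z|)^N$ for all $z\in G$ with $\re z>R+1$. Fix a discrete $\Lambda$-invariant set $Z\subset G$ such that the discs $D(z,\delta)$, $z\in Z$, cover $G$.

\begin{lemma}\label{rec}
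Let $s$ be tempered and let $\lambda\in\Lambda$ with $\re\lambda>0$. Then there is a nonzero polynomial $Q$ with coefficients in $\{-1,0,1\}$ such that $Q(\tau_\lambda)s=0$.
\end{lemma}

\pf Let $\rho$ be a large integer, and put $K=\rho^3$ and $z_0=R+\rho+10$. Constants may now depend on $s$ and $\lambda$, but not on $\rho$. For $0\le k<K$ and $z\in Z\cap D(z_0,\rho+3)$, choose a logarithm $v_{k,z}$ of $\tau_\lambda^ks$ on $D(z,\delta)$ with $|v_{k,z}|\le\rho^C$.

To a subset $I\subset\{0,\dots,K-1\}$ we attach the periods
$$\sum_{k\in I}(v_{k,z}-v_{k,z'}),$$
one for each pair $z,z'$ whose discs meet. There are at most $C\rho^2$ such pairs, and at most $\rho^C$ possibilities for each period. For large $\rho$ we have $\exp(C\rho^2\log\rho)<2^K$. So two different subsets $I,I'$ give the same periods. Put
$$Q(x)=\sum_{k\in I}x^k-\sum_{k\in I'}x^k,\qquad t=Q(\tau_\lambda)s .$$
The corresponding sums of the $v_{k,z}$ glue to a logarithm of $t$ near $G\cap D(z_0,\rho+2)$, bounded by $\rho^C$. By Lemma~\ref{fill} it extends to $\bar D(z_0,\rho+1)$ with the same bound. By (\ref{decay}), $t$ is small on $\bar D(z_0,\rho)$ if $\rho$ is large.

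Consider the discs $D_n=\bar D(z_0+n,\rho+n)$, $n\geq0$. The concentric discs of radius $\rho+n+5$ lie in $\{\re z>R+1\}$, and the size of $t$ on them is at most $M_n=(\rho+n)^C$. If $\rho$ is large, then $\rho+n\ge C_0\log M_n$ for all $n$. Since $D_{n+1}\subset\bar D(z_0+n,\rho+n+2)$, Lemma~\ref{spread} shows by induction that $t$ is small on every $D_n$.

The small logarithms on these discs agree. For $|z-z_0|<1$, we get from (\ref{decay}) on $D_n$ that their common value satisfies
$$|v(z)|\le\exp\big(-c\,((\rho+n)^2-(n+1)^2)\big)\longrightarrow0\qquad(n\to\infty).$$
So $t$ vanishes near $z_0$, and hence on $H$. \qed

\begin{prop}\label{module}
A tempered section $s$ extends to a section of $\cA$ over $\C$. Let $W$ be the $\Z[\Lambda]$-module generated by finitely many such sections. Then:
\begin{itemize}
\item[\rm a)] $W$ is a finitely generated abelian group.
\item[\rm b)] There are a norm on $W\otimes\R$ and a finite set $Z_0\subset Z$ such that $|w|\le\max_{z\in Z_0}\|w\|_z$ for all $w\in W$.
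\item[\rm c)] A subgroup $\Lambda'\subset\Lambda$ of finite index acts unipotently on $W$.
\end{itemize}
\end{prop}

\pf Choose a basis $\lambda_1,\lambda_2$ of $\Lambda$ with positive real parts, and let $Q_1,Q_2$ be given by Lemma~\ref{rec}. After dividing by powers of the variable, their leading and constant coefficients are $\pm1$. The first relation expresses $s$ as an integral combination of the $\tau_{\lambda_1}^ks$ with $k\ge1$. Applying it repeatedly extends $s$ to $\C$. Both relations persist, and they give a).

For b), let $U_n$ be the union of the discs $D(z,\delta)$ with $z\in Z$, $|z|\le n$. Let
$$\partial_n:W\to H^1(U_n,\V)\otimes\Q$$
be the connecting homomorphism of (\ref{exp}). The class $\partial_nw$ is represented by the differences of logarithms of $w$ on these discs. So its norm is at most $C_n\max\|w\|_z$, the maximum being over their centers. It suffices to show that the kernel of some $\partial_n$ is finite.

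These kernels form a decreasing sequence of saturated subgroups of $W$, so they stabilize at a group $W_0$. By Lemma~\ref{fill}, $W_0$ consists of those $w$ such that on every disc some positive multiple $mw$ has a logarithm. In particular $W_0$ is $\Lambda$-stable.

The groups $H^0(D(0,n),j_*\V)$ also stabilize, and their limit $H^0(\C,j_*\V)$ is zero by Lemma~\ref{nofd}. So logarithms on large discs are unique. Hence $w\mapsto\frac1m\log(mw)$ is a well defined $\Lambda$-equivariant homomorphism $W_0\to H^0(\C,\cL)$. It vanishes by Lemma~\ref{nofd}. Thus $W_0$ is the torsion subgroup of $W$, which proves b).

By b) and temperedness, $|\tau_{\lambda_i}^kw|$ grows at most polynomially as $k\to+\infty$, for every $w\in W$. So all eigenvalues of the automorphism $\tau_{\lambda_i}$ of the lattice $W/W_0$ have modulus at most 1. By Kronecker's theorem they are roots of unity. Hence a subgroup of finite index acts unipotently on $W/W_0$ and trivially on $W_0$. This gives c). \qed

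\subsection{End of the proof of Theorem~\ref{polya}}

Let $P:\C\to\C$ be a lift of $\pi\circ f$. It is nonconstant and $\int_{|z|<r}|P'|^2$ grows polynomially, so $P$ is a polynomial. Let $H=\{\re z>R\}$ contain no critical value of $P$, and let $\psi:H\to\C$ be a branch of $P^{-1}$. Then $s=f\circ\psi$ is a section of $X$ over $H$. Since $\psi$ is injective and $|\psi(z)|\le C(1+|z|)$, the area of $s$ over $H\cap D(0,r)$ grows polynomially.

With $\lambda_1,\lambda_2$ as above, put $t_i=\tau_{\lambda_i}s-s$. The difference map is rational, so the $t_i$ extend to sections of $\cA$ over all of $H$. They are tempered by Lemma~\ref{size}. Let $W$ and $\Lambda'$ be as in Proposition~\ref{module} for $t_1,t_2$.

The identity $s=\tau_{\lambda_1}s-t_1$ extends $s$ step by step to $\C$. (At the points of $S$ we use that the action is rational and $X$ is projective.) By the identity theorem, $f=s\circ P$. All differences $u(\lambda)=\tau_\lambda s-s$ lie in $W$. Since $\Lambda'$ acts unipotently on $W$, the section $s$ is quasi-polynomial, and $u$ induces a polynomial map $\Lambda'\to W\otimes\R$ with $u(0)=0$.

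Assume that $s$ is not periodic. Then $u$ takes infinitely many values on $\Lambda'$, so this polynomial map is not constant. Hence, for large $r$,
$$\sum_{\lambda\in\Lambda',\ |\lambda|\le r}|u(\lambda)|^2\ge r^4/C .$$
By Proposition~\ref{module} b) and Lemma~\ref{size}, there is a fixed $n$ such that
$$|u(\lambda)|^2\le C\Big(1+\int_{D(\lambda,n)}s^*\omega\Big).$$
So the area of $s$ over $D(0,r)$ is at least $r^4/C$ for large $r$. The same then holds for $f=s\circ P$, and $\rho_f\ge4$. \qed

\subsection{Some applications}

\begin{cor}\label{rank}
In the situation of Theorem~\ref{polya}, assume that $A$ has Mordell--Weil rank zero over every finite \'etale cover of $E$. Then every entire curve of finite order lies in a fiber or in an algebraic curve.
\end{cor}

\pf Otherwise, in the proof above, $s$ is not periodic and $W\otimes\Q\ne0$. The unipotent action of $\Lambda'$ then fixes an element of $W$ of infinite order. This is a holomorphic, hence algebraic, section over $\C/\Lambda'$. \qed

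\noindent{\bf Proof of Corollary~\ref{brody} }\ Let $f$ be Zariski dense with $\rho_f<4$. We may pull back by a finite \'etale cover of the base $E$. Choose it so that the constant part of the Albanese variety of the generic fiber has maximal dimension, and let $A$ be the quotient by this part. Then $A$ satisfies the hypothesis of Theorem~\ref{polya}. Moreover $A\ne0$, since the Albanese varieties of the fibers vary.

The Albanese map of the generic fiber induces a rational map $\alpha$ over $E$ from $X$ to a smooth projective model of a torsor under $A$. It is nonconstant on the general fiber, so its image has dimension at least 2. The curve $\alpha\circ f$ is Zariski dense in this image. By Theorem~\ref{polya} it lies in an algebraic curve, a contradiction. \qed

\section{Proof of Theorem~\ref{main} and examples}

\subsection{Reduction of the proof}

By subsection 2.1 we may assume that $X$ is minimal, and we may pass to finite \'etale covers. We use the classification of surfaces as in \cite{BHPV}.

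There is no Zariski dense entire curve if $\kappa_X=2$, by Theorem~\ref{ghx}. The same holds if $X$ is ruled with $q_X\ge2$, or if $\kappa_X=1$ and $d_X>0$. Indeed, in these two cases the projection of an entire curve lifts to the universal cover of the base orbifold, which is a disc.

The curve $(z,e^z)$ in $\PP^1\times\PP^1$, the curve $(z\bmod\Lambda,z)$ in $E\times\PP^1$, and a very general one parameter subgroup of an abelian surface are Zariski dense and of finite order. Bielliptic and Enriques surfaces are covered by abelian and K3 surfaces. So it remains to treat K3 surfaces, and surfaces with $\kappa_X=1$ and $d_X\le0$.

Let $Y\to B$ be a projective elliptic fibration and $U\subset B$ a small disc of regular values, over which we choose a section. Taking this section as origin, we get a fiberwise universal covering $\Phi:U\times\C\to Y|_U$.

\begin{lemma}\label{end}
Let $g(z)=\Phi(b(z),w(z))$ be a holomorphic map on $\{|z|>R\}$. Assume that $b$ is nonconstant and extends holomorphically to $\infty$ with $b(\infty)\in U$. Assume that the possibly multivalued function $w$ satisfies $w(z)\sim az^k$ as $z\to\infty$ in $|\arg z|<2\pi$, where $a\ne0$ and $k\ge1$. Then $g$ has Zariski dense image and $|g'|$ grows at most polynomially.
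\end{lemma}

\pf Differentiating the periodicity relations of $\Phi$ gives $|d\Phi|\le C(1+|w|)$ near the fiber over $b(\infty)$. With Cauchy's estimate for $w'$, this bounds $|g'|$.

Suppose that $g$ maps into an irreducible algebraic curve. This curve is finite over $B$, so $g$ has a limit at $\infty$. Then $w$ is bounded along the positive real axis, which is false. \qed

\subsection{The case of K3 surfaces}

By the theorem of Bogomolov and Mumford (see Mori--Mukai '83 \cite{MM} and \cite[VIII.23]{BHPV}), a projective K3 surface $X$ has an ample divisor whose components are rational curves, and it is covered by a family of curves of geometric genus one. So there are a projective elliptic fibration $Y\to B$ and a generically finite surjective morphism $\mu:Y\to X$. The ramification divisor of $\mu$ is a canonical divisor of $Y$. It has degree zero on the fibers, so $\mu$ is \'etale along a general fiber.

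A general fiber meets the preimage of some rational curve transversally, over a smooth point of that curve. Let $\nu:\PP^1\to X$ be the normalization of the rational curve, with $\infty$ mapped to this point. Take the corresponding branch of the preimage as the origin of $\Phi$, and put $\Psi=\mu\circ\Phi$. Then $\Psi$ is locally biholomorphic, and for a suitable coordinate $b$ on $U$ we have
$$\nu(z)=\Psi(1/z,0)\qquad\text{for }|z|>R.$$

Let $T\subset\nu^*T_X$ be the saturation of the image of $d\nu$, and let $k\ge2$ be its degree. Near $\infty$ it is spanned by $\partial/\partial b$. The quotient $\nu^*T_X/T$ has degree $-k$.

We now construct a complex threefold $\mathcal M$ over $\PP^1$ from two pieces. The first is a thin neighborhood of the graph of $\nu$ in $\{|z|<2R\}\times X$. The second is a thin neighborhood of the curve $\{b=1/z,\ y=0\}$ in $\{R<|z|\le\infty\}\times U\times\C$, with coordinates $(z,b,y)$. Over the annulus $R<|z|<2R$ we glue them by
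$$(z,b,y)\mapsto\big(z,\Psi(b,z^ky)\big).$$
After shrinking the pieces we get a manifold $\mathcal M$, in which the two curves form a section over $\PP^1$.

The normal bundle $N$ of this section is obtained from $\nu^*T_X$ by allowing a pole of order $k$ at $\infty$ in the coefficient of $\partial/\partial w$. So there is an exact sequence
$$0\to\cO_{\PP^1}(k)\to N\to\cO_{\PP^1}\to0 .$$
Hence $H^1(N)=0$ and $N$ is globally generated. By Kodaira '62 \cite{Ko1}, every element of $H^0(N)$ is tangent to a deformation of the section. So there is a nearby section with $y(\infty)\ne0$, along which $b$ is still nonconstant.

This section defines a holomorphic map $f:\C\to X$. It is given by the first piece on $\{|z|<2R\}$, and by
$$f(z)=\Psi\big(b(z),z^ky(z)\big)$$
on $\{|z|>R\}$. By Lemma~\ref{end}, $f$ is Zariski dense and has finite order. \qed

\subsection{The case $\kappa_X=1$, $d_X<0$}

Here $B=\PP^1$, and there is a nonconstant map $\PP^1\to B$ all of whose ramification indices over the $i$-th multiple fiber are divisible by $m_i$. If there are three multiple fibers, take the universal cover of the spherical orbifold. Otherwise take a power map.

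Let $Y\to\PP^1$ be a smooth model of the pulled back fibration. It has local holomorphic sections everywhere. These form a torsor under the sheaf $\cA$ attached to its Jacobian. It suffices to find a Zariski dense curve of finite order in $Y$. Choose the coordinate $z$ so that $\infty$ is a regular value.

We have $H^1(\C,\cL)=0$ and $H^1(\C,\mathcal F)=0$. We also have $H^2(\C,j_*\V)=0$, by Artin's vanishing theorem on an affine curve. So (\ref{exp}) gives $H^1(\C,\cA)=0$, and $Y$ has a holomorphic section $s$ over $\C$.

Near $\infty$ write $s(z)=\Phi(1/z,w(z))$. After one turn, $w$ changes by a period $\gamma(z)$, which is holomorphic at $\infty$. The line bundle $\cL$ has degree $-\chi\le0$, so it has a section $e$ without zeros or poles on $\C$ and with a pole of order $\chi$ at $\infty$. By the Laurent decomposition,
$$w=\frac{\gamma\log z}{2\pi i}+(h+O(1))\,e$$
near $\infty$, with an entire function $h$. Lemma~\ref{end} applies to the section $s+\exp((z-h)e)$, with $k=\chi+1$. This section is therefore Zariski dense and has finite order. \qed

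\subsection{The case $\kappa_X=1$, $d_X=0$}

We may assume that $X=X'$. By the canonical bundle formula, $\kappa_X=1$ means that $\deg\cL<0$. So the Jacobian is not constant over any \'etale cover of $E$, and Theorem~\ref{polya} applies. It shows that (d) is necessary. Together with Corollary~\ref{rank} it also gives the last assertion of Theorem~\ref{main}, once we know that (d) is sufficient.

So let $s$ be quasi-polynomial and not periodic. Then $s$ is Zariski dense, and we have to show that it has finite order. Let $\Gamma$ be a multisection of degree $m$. The map $x\mapsto mx-\Gamma$ from $X$ to its Jacobian is generically finite, and it sends $s$ to a quasi-polynomial section. So we may assume that $s$ is a section of $\cA$. After passing to a multiple, we may assume that it maps to zero in $\mathcal F$. By Newton's interpolation formula there are finitely many sections $s_i$ with the same property and integer valued polynomials $p_i$ such that
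$$\tau_\lambda s=\sum_ip_i(\lambda)s_i\qquad(\lambda\in\Lambda').$$

Cover a fundamental domain of $\Lambda'$ by finitely many discs $D(a,r)$ with $a\notin S$, such that $D(a,3r)$ contains at most one point of $S$. The $s_i$ have logarithms on $D(a,3r)$. Hence $\tau_\lambda s=\exp v_\lambda$, with $|v_\lambda|\le C(1+|\lambda|)^k$ on $\bar D(a,2r)$.

In the minimal Weierstrass model over this disc, the exponential map has the homogeneous coordinates
$$\Theta(z,v)=(\sigma^3,\ \sigma^3\wp,\ \sigma^3\wp')\big(v;g_2(z),g_3(z)\big),$$
which are holomorphic in $(z,v)$. Since $\exp$ is injective near the zero section, the nonzero periods are bounded away from zero over $\bar D(a,2r)$. The product formula for $\sigma$ and Cauchy's estimates then give $\log\|\Theta(z,v)\|\le C(1+|v|)^3$ there. On the smooth fiber over $a$, quasi-periodicity gives $\log\|\Theta(a,v)\|\ge-C(1+|v|)^2$.

Apply Jensen's formula to $\Theta(z,v_\lambda(z))$ on $D(a,2r)$. It shows that the area of $s$ over $D(a+\lambda,r)$, measured in the Weierstrass model, is at most $C(1+|\lambda|)^{3k}$. So $s$ has finite order. This completes the proof of Theorem~\ref{main}. \qed

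\subsection{Some examples}

The surfaces below have $\kappa_X=1$ and $d_X=0$. By Buzzard--Lu '00 \cite{BL} they are dominable by $\C^2$, so they carry Zariski dense entire curves.

\begin{cor}\label{mod}
On the elliptic modular surface over $X_1(11)$, every entire curve of finite order is algebraically degenerate.
\end{cor}

\pf The curve $X_1(11)$ has genus one. The pull-back of the surface to a finite \'etale cover is the elliptic modular surface of a subgroup of finite index in $\Gamma_1(11)$. By Shioda '72 \cite[Theorem 5.1]{Sh} it has finitely many sections. Now apply Corollary~\ref{rank}. \qed

Finally we show that case (d) occurs and is destroyed by deformation. Let $\Sigma$ be a curve of genus two with equation $y^2=p(x^2)$, where $p$ is a cubic polynomial. Let $\iota(x,y)=(-x,y)$ and $E=\Sigma/\iota$. For an elliptic curve $F$, let $X_F$ be the minimal resolution of $(\Sigma\times F)/(\iota,-1)$. It is an elliptic surface over $E$ with a section and two singular fibers, both of type $I_0^*$.

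\begin{prop}\label{ex}
The curves $F$ for which $X_F$ carries a Zariski dense entire curve of finite order form a countable dense subset of the moduli space of elliptic curves.
\end{prop}

\pf If $X_F$ carries such a curve, Corollary~\ref{rank} gives a nonconstant map $\Sigma\times_EE'\to F$ for some finite \'etale cover $E'$ of $E$. This leaves only countably many $F$.

Let $\alpha=dx/y$. It is anti-invariant under $\iota$, and its periods form a lattice $\Gamma$. Since isogeny classes are dense, it suffices to construct a non-periodic quasi-polynomial section for $F=\C/\Gamma$.

The two zeros of $\alpha$ lie over one point of $E=\C/\Lambda$, which we take as origin. Fix a nonzero homomorphism $\varepsilon:\Lambda\to\Z$. By Legendre's relation, some linear combination $\ell$ of $z$ and the Weierstrass function $\zeta(z)$ satisfies $\ell(z+\lambda)=\ell(z)+\varepsilon(\lambda)$. The form $\ell\alpha$ is holomorphic on $\tilde\Sigma=\Sigma\times_E\C$. So $\theta=(\ell\alpha,\alpha)$ is a holomorphic 1-form on $\Sigma$ with values in $\W\otimes\C$, where $\W$ is the local system of rank two over $\Q$ with monodromy $\left(\begin{smallmatrix}1&\varepsilon\\0&1\end{smallmatrix}\right)$.

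Let $V$ be the anti-invariant part of $H^1(\Sigma,\Q)$. It has dimension 2. Since $\iota$ acts trivially on $H^0$ and $H^2$, taking anti-invariant parts gives an exact sequence
$$0\to V\to H^1(\Sigma,\W)^-\to V\to0 .$$
The cup product and the determinant on $\W$ define a nondegenerate symmetric form on the middle term, for which the subspace $V$ is isotropic. Choose a rational isotropic complement, and decompose $[\theta]=\xi+\xi'$ accordingly. Thus $\xi\in V\otimes\C$, and $\xi'$ is the lift of $[\alpha]$ to the complement.

As $\theta$ is holomorphic, its class is isotropic. Hence $\xi\cup[\alpha]=0$. Since $\dim V=2$, we get $\xi=a[\alpha]$ with $a\in\C$. So $((\ell-a)\alpha,\alpha)$ has the class $\xi'$. This class is a linear combination of rational classes with coefficients in $\Gamma$. Therefore, for some integer $n\geq1$, all periods of $n(\ell-a)\alpha$ on $\tilde\Sigma$ lie in $\Gamma$.

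Integrating this form from a fixed point of $\iota$, we get a map $u:\tilde\Sigma\to F$ with $u\circ\iota=-u$, that is, a section of $X_F$ over $\C$. In the same way $\alpha$ gives a nonconstant map $u_1:\Sigma\to F$. The difference
$$\tau_\lambda u-u-n\varepsilon(\lambda)u_1$$
is constant and anti-invariant, so it is a point of order at most 2. Hence all second differences of $u$ vanish, while $u$ has infinitely many translates. By Theorem~\ref{main} (d), the proposition follows. \qed

\begin{thebibliography}{99}

\bibitem{BHPV} W.~Barth, K.~Hulek, C.~Peters, A.~Van de Ven, {\it Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem{BLR} S.~Bosch, W.~L\"utkebohmert, M.~Raynaud, {\it N\'eron models}, Springer, 1990.

\bibitem{BL} G.~Buzzard, S.~Lu, Algebraic surfaces holomorphically dominable by $\C^2$, Invent. Math. 139 (2000), 617--659.

\bibitem{Ca} F.~Campana, Orbifolds, special varieties and classification theory, Ann. Inst. Fourier 54 (2004), 499--630.

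\bibitem{CW} F.~Campana, J.~Winkelmann, Dense entire curves in rationally connected manifolds, Algebr. Geom. 10 (2023).

\bibitem{CD} F.~Catanese, M.~Dettweiler, Answer to a question by Fujita on variation of Hodge structures, Adv. Stud. Pure Math. 74 (2017), 73--102.

\bibitem{DL} G.~Dethloff, S.~Lu, Logarithmic surfaces and hyperbolicity, Ann. Inst. Fourier 57 (2007), 1575--1610.

\bibitem{GHS} T.~Graber, J.~Harris, J.~Starr, Families of rationally connected varieties, J. Amer. Math. Soc. 16 (2003), 57--67.

\bibitem{Gr} F.~Gramain, Sur le th\'eor\`eme de Fukasawa--Gel'fond, Invent. Math. 63 (1981), 495--506.

\bibitem{GHX1} B.~Guo, L.~Hou, S.-Y.~Xie, Entire curves on surfaces of log general type, arXiv:2612.24584.

\bibitem{GHX2} B.~Guo, L.~Hou, S.-Y.~Xie, A sharp second main theorem for entire curves on surfaces, arXiv:2612.40979.

\bibitem{Ko1} K.~Kodaira, A theorem of completeness of characteristic systems for analytic families of compact submanifolds of complex manifolds, Ann. of Math. 75 (1962), 146--162.

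\bibitem{Ko2} K.~Kodaira, On compact analytic surfaces II, III, Ann. of Math. 77 (1963), 563--626; 78 (1963), 1--40.

\bibitem{LW} S.~Lu, J.~Winkelmann, Quasiprojective varieties admitting Zariski dense entire holomorphic curves, Forum Math. 24 (2012), 399--418.

\bibitem{MW} Mordell--Weil groups over unramified abelian extensions of function fields, preprint, arXiv:2612.22835.

\bibitem{MM} S.~Mori, S.~Mukai, The uniruledness of the moduli space of curves of genus 11, Lecture Notes in Math. 1016, Springer, 1983, 334--353.

\bibitem{Mu} D.~Mumford, A remark on Mordell's conjecture, Amer. J. Math. 87 (1965), 1007--1016.

\bibitem{NW} J.~Noguchi, J.~Winkelmann, {\it Nevanlinna theory in several complex variables and Diophantine approximation}, Springer, 2014.

\bibitem{NWY} J.~Noguchi, J.~Winkelmann, K.~Yamanoi, Degeneracy of holomorphic curves into algebraic varieties, J. Math. Pures Appl. 88 (2007), 293--306.

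\bibitem{Po} G.~P\'olya, \"Uber ganzwertige ganze Funktionen, Rend. Circ. Mat. Palermo 40 (1915), 1--16.

\bibitem{Sh} T.~Shioda, On elliptic modular surfaces, J. Math. Soc. Japan 24 (1972), 20--59.

\bibitem{Um} H.~Umemura, Some results in the theory of vector bundles, Nagoya Math. J. 52 (1973), 97--128.

\bibitem{Wi} J.~Winkelmann, A projective manifold where Brody and entire curves behave very differently, preprint, 2005.

\bibitem{XY} J.~Xie, X.~Yuan, Partial heights, entire curves, and the geometric Bombieri--Lang conjecture, preprint, 2023.

\end{thebibliography}

\end{document}
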